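\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\VV}{\mathbb V}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\WW}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{theorem}{Theorem}[section]
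\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\title[Abelian varieties with many moduli]
{The Conjecture of Birch and Swinnerton-Dyer for Abelian Varieties with Many Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a finitely generated field $K$ of
characteristic zero, and suppose that $A_{\ol K}$ cannot be defined over a field of
transcendence degree $\leq g$. We prove Tate's form of the conjecture of Birch and
Swinnerton-Dyer for $A$ when $\End(A_{\ol K})=\ZZ$, and the finiteness of the group of
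unramified torsors under $A$ when $A_{\ol K}$ is simple. The hypotheses survive every
finitely generated extension of $K$, so that arbitrarily large ranks are covered.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a field finitely generated over $\QQ$ and let $A$ be an abelian variety of
dimension $g\geq1$ over $K$. The group $A(K)$ is finitely generated, and a basic problem is
to read off its rank from the reductions of $A$ over finite fields. For number fields the
answer is predicted by Birch and Swinnerton-Dyer. Tate (1965) extended their prediction to
all $K$, in the following way.

Choose a \emph{model} of $A$, that is, an integral regular scheme $\cU$ of finite type over
$\ZZ$ with function field $K$, over which $A$ extends to an abelian scheme $\cA$. Put
$d=\dim\cU$ and
$$
L(A,s)=\prod_{u}\det\bigl(1-N(u)^{-s}\Fr_u\ \big|\ H^1(\cA_{\ol u},\QQ_\ell)\bigr)^{-1}.
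$$
Here $u$ runs over the closed points of $\cU$, $N(u)$ is the order of the residue field,
$\Fr_u$ is the geometric Frobenius, and $\ell\nmid N(u)$. The product converges for
$\operatorname{Re}s>d+\frac12$. A change of model multiplies it by a holomorphic function
without zeros on $\operatorname{Re}s>d-\frac12$.

\begin{conjecture}[{\cite{Ta}}]\label{conj}
The function $L(A,s)$ continues meromorphically to a half plane containing $s=d$, and
$$
\ord_{s=d}L(A,s)=\rk A(K).
$$
\end{conjecture}

Tate makes the same conjecture in positive characteristic. There Milne \cite{Mi} proved it
for constant abelian varieties over curves. Higher dimensional bases, and the relation with
Tate--Shafarevich groups and with Tate's conjecture for divisors, are studied in \cite{Ke}
and \cite{EKQ}.

In characteristic zero and for $d\geq2$, the conjecture has mostly been studied through
Nagao's formula \cite{Na}, which expresses the rank as an average of Frobenius traces (see
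Corollary \ref{cor:nagao}). Rosen and Silverman \cite{RS}, and then Hindry, Pacheco and
Wazir \cite{HPW}, deduced formulas of this kind from Tate's conjecture on the pole of the
$L$-function of $H^2$ of a total space. The typical unconditional result is this one:

\begin{theorem*}[{\cite{RS}}]
Nagao's formula holds for the generic fibre of a rational elliptic surface over a number
field.
\end{theorem*}

What makes this case accessible is that the total space has no holomorphic $2$-forms. That
property is lost after a sufficiently ramified base change. We know of no earlier example
of a nonzero abelian variety in characteristic zero for which Conjecture \ref{conj} was
proved over all finite extensions of $K$.

Our main result is that a very general abelian variety of dimension $\geq2$ is such an
example. Let $\mu(A)$, the \emph{number of moduli} of $A$, be the least transcendence degree
over $\QQ$ of a subfield of $\ol K$ over which $A_{\ol K}$ can be defined. Thus
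$0\leq\mu(A)\leq g(g+1)/2$.

\begin{theorem}\label{thm:A}
Let $A$ be an abelian variety of dimension $g$ over a finitely generated field $K$ of
characteristic zero. Assume that $\End(A_{\ol K})=\ZZ$ and $\mu(A)>g$. Then $L(A,s)$ is
meromorphic for $\operatorname{Re}s>d-\frac12$, and
$$
\ord_{s=d}L(A,s)=\rk A(K).
$$
\end{theorem}

The second result concerns torsors. For a point $v$ of codimension one of $\cU$, let
$K_v^{sh}$ be the fraction field of the strict henselization at $v$, and put
$$
\Sha(A,\cU)=\ker\Bigl\{H^1(K,A)\to\prod_vH^1(K_v^{sh},A)\Bigr\}.
$$
This group grows when $\cU$ shrinks, and it contains the group defined with completions in
place of strict henselizations. (For a Tate--Shafarevich group of the latter kind and
isotrivial $A$, finiteness was proved by Sa\"idi and Tamagawa \cite{ST}.)

\begin{theorem}\label{thm:B}
Let $A$ be an abelian variety of dimension $g$ over a finitely generated field $K$ of
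characteristic zero. Assume that $A_{\ol K}$ is simple and $\mu(A)>g$. Then $\Sha(A,\cU)$ is
finite for every model $\cU$, and for every prime $\ell$ the Kummer map
$$
A(K)\otimes\QQ_\ell\to H^1\bigl(\pi_1(\cU_\QQ),V_\ell A\bigr)
$$
is bijective.
\end{theorem}

Behind Theorem \ref{thm:A} lies a statement of complex geometry. It says that the
Mordell--Weil group is a topological invariant.

\begin{theorem}\label{thm:C}
Let $\cA\to B$ be an abelian scheme of relative dimension $g$ over a smooth complex variety.
Assume that the geometric generic fibre has endomorphism ring $\ZZ$ and that the period map
has generic rank $>g$. Then every continuous section of $\cA\to B$ is homotopic to exactly
one algebraic section.
\end{theorem}

\begin{remarks}
(1) The hypotheses of Theorems \ref{thm:A} and \ref{thm:B} pass to all twists of $A$ and to
all finitely generated extensions of $K$. The rank is unbounded over finite extensions, by
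Frey and Jarden \cite{FJ}. By contrast, the Kuga families over arithmetic quotients studied
by Silverberg \cite{Si} and Mok--To \cite{MT} have finite Mordell--Weil groups.

(2) The bound in Theorem \ref{thm:C} is sharp: the conclusion fails for the Jacobians of
hyperplane sections of a K3 surface, which have $g$ moduli (Example \ref{ex:K3}). Real
multiplication lowers the bound. The general statements are Theorems \ref{thm:L} and
\ref{thm:sha}.

(3) We do not prove Conjecture \ref{conj} in general. Our hypotheses always force
$\mu(A)\geq2$, which excludes number fields and elliptic curves.
\end{remarks}

Here is an outline of the method. Spread $A$ out to an abelian scheme over a complex variety
$B$, and let $\VV$ be the local system of first homology groups. The behaviour of $L(A,s)$ at
$s=d$ is governed by $H^1(B,\VV)$, and we want this mixed Hodge structure to be of type
$(0,0)$. As in Nori's connectivity theorem \cite{No}, it is enough to kill the top step of
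the Hodge filtration, but this has to be done on every $B$, however ramified over the moduli
space.

A class in that step is represented by a closed $1$-form $\phi$ with values in the Hodge
bundle. The kernel of $\phi$ is a foliation of codimension $\leq g$, so the abelian variety
varies along its leaves. In \S3 we show that this forces the class of $\phi$ to vanish. The
tool is a differential argument going back to Ax \cite{Ax}, in the form given to it by
Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. Related uses of functional
transcendence are the work of Andr\'e--Corvaja--Zannier \cite{ACZ} and Gao \cite{Ga} on Betti
maps, and that of Bakker \cite{Ba} on Lagrangian fibrations.

For Theorem \ref{thm:B} there is one more difficulty, since $\VV_\CC$ may have unitary
summands and then $H^1(B,\VV)$ need not be of type $(0,0)$. In \S4 we construct a second
abelian scheme $\cA'$, with a section whose class identifies $H^1(B,\VV)$ with
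$\Hom(\VV',\VV)$. The theorems of Faltings and Zarhin on homomorphisms of abelian varieties
then produce the required points.

\section{Notation}

\noindent(i) Varieties are irreducible and quasiprojective. Local systems and fundamental
groups of complex varieties refer to the classical topology. We write $G_F$ for the absolute
Galois group of a field $F$.

\medskip\noindent(ii) For $K$, $A$, $\cU$ as above, $k$ is the algebraic closure of $\QQ$ in
$K$, and $n=d-1$. We fix $\ol k\subset\CC$ and put $U=\cU_\QQ$ and $B=U\times_k\CC$. After
shrinking $\cU$, these are smooth affine varieties of dimension $n$ over $k$ and $\CC$. The
letter $\cA$ is kept for all base changes. Rational sections of an abelian scheme over a
smooth variety are regular, so $\cA(U)=A(K)$.

\medskip\noindent(iii) Let $\cA$ be an abelian scheme over any smooth complex variety $B$. We
write $\TT$ for the local system of the groups $H_1(\cA_b,\ZZ)$ and $\VV=\TT\otimes\QQ$. This
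is a polarizable variation of Hodge structure of type $\{(0,-1),(-1,0)\}$. Let
$(\cV,\nabla)$ be the associated algebraic bundle with its Gauss--Manin connection, and
$F^0\cV$ the Hodge subbundle. Since $\nabla$ has regular singularities, flat subbundles and
flat endomorphisms of $\cV$ are algebraic (\cite{De2}).

We let $\mu(\cA)$ be the generic rank of the period map, i.e.\ the dimension of the image of
$B$ in a moduli space of polarized abelian varieties. In the situation of (ii) it equals
$\mu(A)$. We call $\cA$ \emph{simple} if its geometric generic fibre is simple.

\medskip\noindent(iv) The exponential sequence $0\to\TT\to\operatorname{Lie}\cA\to\cA\to0$
gives a map
$$
\delta:\cA(B)\to H^1(B,\TT)
$$
on algebraic sections. The same sequence for continuous sections identifies $H^1(B,\TT)$ with
the group of their homotopy classes. The reduction of $\delta(x)$ modulo $m$ is the Kummer
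class $\delta_m(x)\in H^1(B,\cA[m])$, which vanishes exactly when $x\in m\cA(B)$. If
$H^0(B,\VV)=0$, then $\cA$ has no constant part and $\cA(B)$ is finitely generated by the
Lang--N\'eron theorem \cite{LN}. In that case $\delta$ is injective.

\medskip\noindent(v) We use the following results of Deligne (\cite{De1}, \S4). The
invariants $H^0(B,\VV)$ form a constant sub-variation of $\VV$, and likewise for tensor
constructions on $\VV$. The local system $\VV$ is semisimple, and the identity component of
the Zariski closure of its monodromy is a semisimple group. The functor $\cA\mapsto\TT$ is an
equivalence between abelian schemes over $B$ and polarizable torsion free integral variations
of type $\{(0,-1),(-1,0)\}$. Moreover, a polarizable complex variation on $B$ is a direct sum
of sub-variations which are irreducible as local systems (\cite{De4}, 1.13).

\medskip\noindent(vi) For a polarizable variation $\WW$ on $B$, the groups $H^i(B,\WW)$ carry
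graded polarizable mixed Hodge structures. These are functorial in $\WW$, and compatible with
tensoring by constant Hodge structures and with the Leray spectral sequence of a smooth
projective morphism (\cite{Sa}).

\section{Spreads and monodromy}

In this section and the next, $\cA$ is a simple abelian scheme over a smooth complex variety
$B$. Fix a countable algebraically closed field $k_0\subset\CC$ and a descent of $\cA\to B$ to
$k_0$.

\begin{definition}
A point $b\in B(\CC)$ is generic if it lies on no proper closed subset defined over $k_0$.
\end{definition}

The fibre $\cA_b$ over a generic point is a simple abelian variety. The next lemma is well
known (cf.\ \cite{Ko}, \S2).

\begin{lemma}\label{lem:spread}
Let $f:Z\to B$ be a morphism of smooth varieties whose image contains a generic point. Then
$f_*\pi_1(Z)$ is normalized by a subgroup of finite index of $\pi_1(B)$.
\end{lemma}

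\begin{proof}
Choose a smooth compactification of $Z$ with normal crossing boundary. Spread it out, together
with $f$, over a smooth finitely generated $k_0$-algebra $R\subset\CC$, and put
$S=\Spec R\times_{k_0}\CC$. After enlarging $R$ we obtain a family $\cZ\to S$ with connected
fibres, which is the complement of a relative normal crossing divisor in a smooth projective
family, and a morphism $\tilde f:\cZ\to B$ defined over $k_0$. The fibre over the point of $S$
given by $R\subset\CC$ is $Z$, and $\tilde f|_Z=f$.

Since $\cZ\to S$ is a topological fibre bundle, the image of $\pi_1(Z)$ is normal in
$\pi_1(\cZ)$. The closure of $\tilde f(\cZ)$ is defined over $k_0$ and contains a generic
point. Hence $\tilde f$ is dominant, and $\tilde f_*\pi_1(\cZ)$ has finite index in
$\pi_1(B)$.
\end{proof}

\begin{lemma}\label{lem:noinv}
Let $f$ be as in Lemma \ref{lem:spread}, and assume that the period map of $f^*\cA$ is not
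constant. Then $f^*\VV$ has no nonzero invariants and no nonzero coinvariants.
\end{lemma}

\begin{proof}
The invariants form a constant sub-variation. At a point lying over a generic $b$ they give a
sub-Hodge structure of $H_1(\cA_b,\QQ)$, which is irreducible. They cannot be everything,
because the period map is not constant. So they vanish. The polarization makes $f^*\VV$
self-dual, whence the assertion on coinvariants.
\end{proof}

\section{Closed one-forms of small rank}

Let $\LL$ be a direct summand of the local system $\VV_\CC$, and let $\cL\subset\cV$ be the
corresponding flat algebraic bundle. A $\nabla$-closed algebraic form
$\phi\in H^0(B,\Omega^1_B\otimes\cL)$ has a class $[\phi]\in H^1(B,\LL)$. By the \emph{rank}
of $\phi$ we mean the generic rank of the map $\phi:T_B\to\cL$. The main technical result of
the paper is the following.

\begin{theorem}\label{thm:forms}
Assume that $\LL$ is irreducible under every subgroup of finite index of $\pi_1(B)$. Let
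$\phi\in H^0(B,\Omega^1_B\otimes\cL)$ be a closed algebraic form of rank $r$. Then
$$
r<\rk\LL\quad\text{and}\quad r<\mu(\cA)\quad\Longrightarrow\quad[\phi]=0.
$$
\end{theorem}

The proof depends on the next lemma, which is the main step in the proof of the Ax--Schanuel
theorem of \cite{BCFN}. We include the short argument.

\begin{lemma}\label{lem:ax}
Let $\omega$ be an algebraic $1$-form on a smooth variety $Z$, with values in a matrix algebra
$\mathfrak{gl}_N$, such that $d\omega+\omega\wedge\omega=0$. Suppose that there is a
holomorphic map $\iota:\Lambda\to Z$ from a connected complex manifold, with Zariski dense
image, such that $\iota^*\omega=0$. Then there is a Lie subalgebra
$\fs\subset\mathfrak{gl}_N$ such that $\omega(T_zZ)=\fs$ for all $z$ in a dense Zariski open
subset of $Z$.
\end{lemma}

\begin{proof}
Shrink $Z$ so that $\omega$ has constant rank. This removes a proper analytic subset from
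$\Lambda$, which stays connected and keeps a Zariski dense image. Now
$\gamma(z)=\omega(T_zZ)$ defines a morphism from $Z$ to a Grassmannian.

If $\xi$ is a local holomorphic vector field with $\omega(\xi)=0$, Cartan's formula gives
$$
\operatorname{Lie}_\xi\omega=i_\xi\,d\omega=-i_\xi(\omega\wedge\omega)=0.
$$
The flow of $\xi$ thus preserves $\omega$, and hence $\gamma$. So $d\gamma$ vanishes on
$\ker\omega$. It follows that $\gamma\circ\iota$ is constant, and by density $\gamma$ is
constant. Call its value $\fs$. As $\omega$ takes values in $\fs$, so does $d\omega$, and
$[\omega(\xi),\omega(\xi')]=-d\omega(\xi,\xi')\in\fs$ for all $\xi,\xi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
Put $m=\rk\LL$ and suppose that $[\phi]\neq0$. Give $\cE=\cL\oplus\cO_B\,\epsilon$ the
connection extending that of $\cL$ with $\nabla\epsilon=\phi$. It is flat because $\phi$ is
closed. Its local system is an extension of $\CC$ by $\LL$ with class $\pm[\phi]$.

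\medskip\noindent\emph{Step 1. The Zariski closure of a leaf.}
Choose a generic point $b$ at which $\phi$ has rank $r$ and the period map has rank
$\mu(\cA)$. For vector fields $\xi,\xi'$ in $\ker\phi$ we have
$\phi([\xi,\xi'])=-(\nabla\phi)(\xi,\xi')=0$. So $\ker\phi$ is a foliation of codimension $r$
near $b$. Let $\Lambda$ be a small polydisc around $b$ in its leaf. Since $r<\mu(\cA)$, the
period map is not constant on $\Lambda$.

A flat frame of $\cL|_\Lambda$ defines a holomorphic map $\iota$ from $\Lambda$ to the frame
bundle of $\cL$. Let $Z$ be the smooth locus of the Zariski closure of $\iota(\Lambda)$, and
let $f:Z\to B$ be the projection. The tautological frame of $f^*\cL$, together with
$\epsilon$, trivializes $f^*\cE$. In this trivialization the connection is $d+\omega$ with
$$
\omega=\begin{pmatrix}\alpha&\beta\\0&0\end{pmatrix},
$$
where $\alpha$ is the connection matrix of $f^*\cL$ and $\beta$ is the column of coordinates
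of $f^*\phi$. By construction $\iota^*\alpha=0$ and $\iota^*\beta=0$. By Lemma \ref{lem:ax} we
may shrink $Z$ so that $\omega(T_zZ)$ is a fixed Lie algebra $\fs$. Then
$$
W:=\beta(T_zZ)\subset\CC^m
$$
does not depend on $z$, and $\dim W\leq r<m$.

The set $\iota^{-1}(Z)$ is open and dense in $\Lambda$. Each proper closed subset of $B$
defined over $k_0$ misses $b$, and so meets $\Lambda$ in a nowhere dense set. By Baire's
theorem $f(Z)$ contains a generic point. Thus Lemmas \ref{lem:spread} and \ref{lem:noinv}
apply to $f$. In particular $f^*\LL$ has no nonzero coinvariants.

\medskip\noindent\emph{Step 2. Translations in the monodromy.}
Fix $z\in Z$. In the given frame at $z$, the monodromy of $\cE$ consists of affine
transformations of $\CC^m$. Write
$\tau_v=\left(\begin{smallmatrix}1&v\\0&1\end{smallmatrix}\right)$ for the translations. Let
$\Gamma'\subset\pi_1(B,f(z))$ be a subgroup of finite index normalizing $f_*\pi_1(Z,z)$. Let
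$G$ and $G_Z$ be the Zariski closures of the monodromy images of $\Gamma'$ and of
$\pi_1(Z,z)$. Then $G$ normalizes $G_Z$.

The translations in $G$ form a $\Gamma'$-stable linear subspace of $\CC^m$, hence $0$ or
$\CC^m$. In the first case $G$ acts faithfully and irreducibly on $\CC^m$, so it is reductive.
The extension then splits over $\Gamma'$. This is impossible, since restriction to a subgroup
of finite index is injective on $H^1(B,\LL)$. Hence $G$ contains all translations.

For $\gamma\in G_Z$ with linear part $a$, and any $v\in\CC^m$, it follows that
$$
\tau_{v-av}=\tau_v\gamma\tau_v^{-1}\gamma^{-1}\in G_Z.
$$
The vectors $v-av$ generate $\CC^m$, because $f^*\LL$ has no coinvariants. Therefore $G_Z$
contains all translations as well.

\medskip\noindent\emph{Step 3. Conclusion.}
The connection $d+[\omega,\ \cdot\ ]$ on $\End(f^*\cE)$ preserves the constant subbundle
$\fs\otimes\cO_Z$. Hence the monodromy of $\pi_1(Z,z)$ normalizes $\fs$, and so does $G_Z$.
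For $\left(\begin{smallmatrix}a&w\\0&0\end{smallmatrix}\right)\in\fs$ and $v\in\CC^m$, Step 2
gives
$$
\begin{pmatrix}a&w-av\\0&0\end{pmatrix}
=\tau_v\begin{pmatrix}a&w\\0&0\end{pmatrix}\tau_v^{-1}\in\fs.
$$
So $av\in W$ for every $v$. In other words, $\alpha$ takes its values in $\Hom(\CC^m,W)$. But
then $f^*\LL$ has the nonzero trivial quotient $\CC^m/W$, contrary to Step 1.
\end{proof}

\section{Capturing cohomology classes by sections}

Let $\cA$ be an abelian scheme over a smooth complex variety $B$.

\begin{definition}\label{def:many}
{\rm(i)} If $\cA$ is simple of relative dimension $g$, put $\rho(\cA)=g/[E:\QQ]$, where $E$ is
a totally real field of largest degree in the endomorphism algebra of the geometric generic
fibre. Thus $\rho(\cA)\leq g$.

{\rm(ii)} We say that $\cA$ has many moduli if, on a finite \'etale cover of a dense open
subset of $B$, it is isogenous to a product of simple abelian schemes $\cA_i$ with
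$\mu(\cA_i)>\rho(\cA_i)$.

{\rm(iii)} We say that $\cA$ has no flat part if $F^0\cV$ contains no nonzero flat subbundle.

{\rm(iv)} An abelian variety $A$ over $K$ is said to have one of these properties if the
abelian scheme $\cA\to B$ of \S1\,{\rm(ii)} has it.
\end{definition}

Both properties are insensitive to isogenies, to shrinking $B$, and to finite \'etale covers.
For (iii), note that the largest flat subbundle of $F^0\cV$ on a Galois cover is Galois
stable. Property (iii) passes to factors and to products. If $\cA$ has many moduli, then
$H^0(B,\VV)=0$ by Lemma \ref{lem:noinv}.

A simple abelian scheme satisfies the following condition after a finite \'etale cover:
\begin{itemize}
\item[$(*)$] the Zariski closure of the monodromy of $\VV$ is connected, and all endomorphisms
of the geometric generic fibre are defined over $B$.
\end{itemize}

\begin{theorem}\label{thm:univ}
Let $\cA$ be simple with $\mu(\cA)>\rho(\cA)$, and assume $(*)$.

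{\rm(i)} There are an abelian scheme $\cA'\to B$, with rational homology $\VV'$, and a section
$x\in\cA'(B)$ such that
$$
\Hom(\VV',\VV)\to H^1(B,\VV),\qquad\psi\mapsto\psi_*\delta(x),
$$
is bijective. Here $\Hom$ denotes homomorphisms of local systems.

{\rm(ii)} If $\cA$ has no flat part, then $\delta:\cA(B)\otimes\QQ\to H^1(B,\VV)$ is bijective.
\end{theorem}

We need two lemmas. The first collects standard facts.

\begin{lemma}\label{lem:std}
Let $\cA\to B$ be any abelian scheme, and put $H=H^1(B,\VV)$.

{\rm(i)} The Hodge types $(p,q)$ of $H$ satisfy $-1\leq p,q\leq1$ and $p+q\geq0$.

{\rm(ii)} Every class in $F^1H_\CC$ is represented by a closed algebraic form in
$H^0(B,\Omega^1_B\otimes F^0\cV)$.

{\rm(iii)} The image of $\cA(B)\otimes\QQ$ under $\delta$ is the space $W_0H\cap F^0H_\CC$ of
Hodge classes.
\end{lemma}

\begin{proof}
Let $\pi:X\to B$ be the dual abelian scheme, so that $\VV=R^1\pi_*\QQ(1)$ and
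$F^0\cV=\pi_*\Omega^1_{X/B}$. Multiplication by $2$ acts on $R^i\pi_*\QQ$ by $2^i$. So the
Leray spectral sequence degenerates, and $H$ is the eigenspace of $[2]^*$ on $H^2(X,\QQ(1))$
for the eigenvalue $2$. As $X$ is smooth, this gives (i).

Let $\ol X$ be a smooth projective compactification of $X$ with normal crossing boundary. A
class $h\in F^1H_\CC$ is represented by a closed logarithmic $2$-form $\eta$ on $\ol X$
(\cite{De1}, 3.2). The restriction of $\eta$ to a fibre of $\pi$ is a holomorphic form with
zero class, hence zero. Thus $\eta$ has an image $\phi$ in
$H^0(B,\Omega^1_B\otimes\pi_*\Omega^1_{X/B})$. By the description of the Gauss--Manin
connection as the first differential of the Leray spectral sequence \cite{KO}, the form $\phi$
is closed and represents $h$. This is (ii).

The space $W_0H^2(X,\QQ(1))$ is the image of $H^2(\ol X,\QQ(1))$. By semisimplicity of
polarizable Hodge structures and the Lefschetz $(1,1)$-theorem, a nonzero multiple of a Hodge
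class $h\in H$ is the Chern class of a line bundle on $X$. This bundle is algebraically trivial
on the fibres, so it defines a section $y$ of $\operatorname{Pic}^0(X/B)=\cA$. Conversely,
every section comes from such a bundle, by pulling back the Poincar\'e bundle. In both
directions, $\delta(y)$ is up to sign the component in $H$ of the Chern class. This is the
usual formula for the cohomology class of a normal function (\cite{Zu}, \S3), and (iii)
follows.
\end{proof}

Now let $\cA$ be as in Theorem \ref{thm:univ}. Let $D=\End(\VV)$ be the algebra of
endomorphisms of the local system. It is semisimple and carries a Hodge structure of weight
$0$. The maps $D\otimes\VV\to\VV$ and $D\otimes H\to H$ respect the Hodge structures. The
circle group acts on $D_{\mathbb R}$ by algebra automorphisms, and, being connected, it fixes
the centre. Hence the centre of $D$ lies in the division algebra $\End(\cA)\otimes\QQ$. It is
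therefore a field, and \emph{$D$ is a simple algebra}.

Let $E$ be as in Definition \ref{def:many}. The eigenspaces $\VV_\sigma$ of $E$ are real
sub-variations, so both Hodge numbers of each are equal to $\rho(\cA)$. Decomposing each of
them by \S1\,(v), we get
$$
\VV_\CC=\bigoplus_j\LL_j,\qquad\rk F^0\cL_j\leq\rho(\cA),
$$
where the $\LL_j$ are sub-variations that are irreducible as local systems. By $(*)$ they stay
irreducible under subgroups of finite index. The projectors $e_j\in D_\CC$ are of type $(0,0)$.
Hence they act on each Hodge component $H^{p,q}$ of $Gr^WH_\CC$.

Call $\LL_j$ \emph{mixed} if both types $(0,-1)$ and $(-1,0)$ occur in it. At least one
$\LL_j$ is mixed, for otherwise $F^0\cV$ would be flat and the period map constant. Further,
\emph{$\cA$ has no flat part if and only if all $\LL_j$ are mixed}. Indeed, if $\LL_j$ is not
mixed, then it or its complex conjugate lies in $F^0\cV$. Conversely, a nonzero flat subbundle
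of $F^0\cV$ is mapped by some $e_j$ onto $\cL_j$, and then $\cL_j\subset F^0\cV$.

\begin{lemma}\label{lem:types}
If the type $(-1,0)$ occurs in $\LL_j$, then $e_jH^{1,q}=0$ for all $q$. If the type $(0,-1)$
occurs in $\LL_j$, then $e_jH^{p,1}=0$ for all $p$.
\end{lemma}

\begin{proof}
Represent $h\in F^1H_\CC$ by a form $\phi$ as in Lemma \ref{lem:std}\,(ii). Then $e_j\phi$ is
closed and algebraic, takes values in $F^0\cL_j$, and represents $e_jh$. Its rank is at most
$\rk F^0\cL_j\leq\rho(\cA)<\mu(\cA)$. If $(-1,0)$ occurs in $\LL_j$, its rank is also less
than $\rk\LL_j$, and Theorem \ref{thm:forms} gives $e_jh=0$. The second assertion follows by
applying the first to the complex conjugate decomposition of $\VV_\CC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
If $\LL_j$ is mixed, Lemmas \ref{lem:types} and \ref{lem:std}\,(i) show that $e_j$ kills every
$H^{p,q}$ except $H^{0,0}$. When $\cA$ has no flat part this holds for all $j$. Then $H$ is of
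type $(0,0)$, and (ii) follows from Lemma \ref{lem:std}\,(iii) and \S1\,(iv).

We turn to (i). The $D$-module $H/W_0H$ is defined over $\QQ$, and its complexification is
killed by $e_j$ for a mixed $\LL_j$. A nonzero module over the simple algebra $D$ is faithful,
and remains faithful over $\CC$. So $H=W_0H$ is pure of weight $0$. Put
$$
\VV'=\Hom_D(H,\VV)=\ker\bigl\{\Hom(H,\VV)\to\Hom(D\otimes H,\VV)\bigr\}.
$$
This is a polarizable variation of weight $-1$ which admits a lattice, and
$$
\VV'_\CC\subset\bigoplus_j\Hom(e_jH_\CC,\LL_j).
$$
By Lemma \ref{lem:types} the possible Hodge types are as follows.
$$
\begin{array}{c|c|c}
\LL_j&e_jH_\CC&\Hom(e_jH_\CC,\LL_j)\\ \hline
(0,-1),\ (-1,0)&(0,0)&(0,-1),\ (-1,0)\\
(0,-1)&(0,0),\ (1,-1)&(0,-1),\ (-1,0)\\
(-1,0)&(0,0),\ (-1,1)&(-1,0),\ (0,-1)
\end{array}
$$
Hence $\VV'$ is the rational homology of an abelian scheme $\cA'\to B$.

The variation $\VV'$ is a direct summand of $H^\vee\otimes\VV$, and $H$ is a projective
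$D$-module. Therefore
$$
H^1(B,\VV')=\Hom_D(H,H)\subset H^\vee\otimes H
$$
as Hodge structures. The identity of $H$ is a Hodge class. By Lemma \ref{lem:std}\,(iii) there
is $x\in\cA'(B)$ with $\delta(x)=c\cdot\mathrm{id}_H$ for some integer $c\neq0$.

Finally, evaluation at $h\in H$ defines $\mathrm{ev}_h:\VV'\to\VV$, and
$h\mapsto\mathrm{ev}_h$ is an isomorphism $H\simeq\Hom(\VV',\VV)$. Indeed the corresponding
statement is clear for the module $D$, and $H$ is a direct summand of a free module. Since
$(\mathrm{ev}_h)_*\delta(x)=ch$, this proves (i).
\end{proof}

\begin{corollary}\label{cor:top}
If $\cA$ has many moduli and no flat part, then $\delta:\cA(B)\to H^1(B,\TT)$ is bijective.
\end{corollary}

\begin{proof}
The map is injective by \S1\,(iv). Choose a finite \'etale Galois cover $B'$ of a dense open
$B^\circ\subset B$ on which $\cA$ is isogenous to a product of abelian schemes as in Theorem
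\ref{thm:univ}. Then $\cA(B')\otimes\QQ=H^1(B',\VV)$. Taking Galois invariants gives the same
equality on $B^\circ$. It then holds on $B$, because $\cA(B)=\cA(B^\circ)$ and $H^1(B,\VV)$
injects into $H^1(B^\circ,\VV)$.

Let $h\in H^1(B,\TT)$. We now know that $mh=\delta(x)$ for some $m\geq1$ and some $x$. Then
$\delta_m(x)=0$, so $x=my$, and $h-\delta(y)$ is killed by $m$. Such a class comes from
$H^0(B,\TT/m\TT)$, that is, from an $m$-torsion section.
\end{proof}

Theorem \ref{thm:C} follows from Corollary \ref{cor:top} and part (i) of the next result.

\begin{proposition}\label{prop:noflat}
Let $\cA$ be simple of relative dimension $g$, with $\mu(\cA)>\rho(\cA)$. Then $\cA$ has no
flat part if the endomorphism algebra of its geometric generic fibre either
{\rm(i)} has centre $\QQ$, or {\rm(ii)} contains a totally real field of degree $g$.
\end{proposition}

\begin{proof}
We may assume $(*)$, and must show that all $\LL_j$ are mixed. In case (i) the centre of $D$
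is $\QQ$, as it lies in the centre of $\End(\cA)\otimes\QQ$. So $D_\CC$ is a matrix algebra
and the $\LL_j$ are isomorphic local systems. The line $\Hom(\LL_i,\LL_j)=e_jD_\CC e_i$ is
stable under the circle group, so an isomorphism $\LL_i\simeq\LL_j$ shifts all Hodge types by
the same amount. One $\LL_j$ is mixed, hence all are.

In case (ii) each $\VV_\sigma$ has rank $2$ and is mixed. If it were reducible, the connected
semisimple monodromy group would act trivially on it. This contradicts $H^0(B,\VV)=0$. So the
$\LL_j$ are the $\VV_\sigma$.
\end{proof}

\section{The order of vanishing of the $L$-function}

We return to the situation of \S1\,(ii), and assume that $A\neq0$ has many moduli. The group
$\cA(B)$ is finitely generated. A section not defined over $\ol k$ would have uncountably many
conjugates under $\operatorname{Aut}(\CC/\ol k)$. Hence
\begin{equation}\tag{5.0}
\cA(B)=\cA(U_{\ol k})=\cA(U_{k_1})\quad\text{for some finite Galois extension }k_1/k.
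\end{equation}
Thus $M=\cA(B)\otimes\QQ$ is an Artin representation of $G_k$, with $M^{G_k}=A(K)\otimes\QQ$.
Let $L(M,s)$ be its Artin $L$-function. In view of Proposition \ref{prop:noflat}, Theorem
\ref{thm:A} is a special case of the following.

\begin{theorem}\label{thm:L}
Assume that $A$ has many moduli and no flat part. Then
$$
L(A,s)=\frac{R(s)}{L(M,s-d+1)},
$$
where $R(s)$ is holomorphic and without zeros for $\operatorname{Re}s>d-\frac12$. In
particular Conjecture \ref{conj} holds for $A$.
\end{theorem}

\begin{proof}
The assertion does not depend on the model. Fix a prime $\ell$. Shrink $\cU$ so that it is
affine and smooth over $S=\Spec\cO_k[1/N]$, where $\ell\mid N$, with geometrically connected
fibres of dimension $n$. Let $\cF$ be the dual of the lisse sheaf $V_\ell\cA$. After enlarging
$N$, the direct images with compact support of $\cF$ are lisse on $S$. Write
$H^j_c=H^j_c(U_{\ol k},\cF)$.

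For a closed point $\fp\in S$ of norm $q$, let $L_\fp(s)$ be the product of the Euler factors
at the points above $\fp$. Grothendieck's trace formula gives
$$
L_\fp(s)=\prod_{j=0}^{2n}\det\bigl(1-q^{-s}\Fr_\fp\mid H^j_c\bigr)^{(-1)^{j+1}}.
$$
We have $H^0(U_{\ol k},V_\ell\cA)=0$. By Corollary \ref{cor:top} and the comparison theorem,
the Kummer map $M\otimes\QQ_\ell\to H^1(U_{\ol k},V_\ell\cA)$ is bijective, and it is
$G_k$-equivariant. The representation $M$ is self-dual, being defined over $\QQ$. So
Poincar\'e duality yields
$$
H^{2n}_c=0,\qquad H^{2n-1}_c\simeq M\otimes\QQ_\ell(-n).
$$
Consequently
\begin{equation}\tag{5.1.1}
L_\fp(s)=\det\bigl(1-q^{n-s}\Fr_\fp\mid M\bigr)\cdot R_\fp(q^{-s}),
\end{equation}
where $R_\fp(T)\in\QQ(T)$ is the contribution of the degrees $j\leq2n-2$.

The sheaf $\cF$ is pure of weight $1$, so $H^j_c$ has weights $\leq j+1$ by Deligne's theorem
(\cite{De3}, 3.3.1). Hence the reciprocal zeros and poles of $R_\fp$ have absolute value
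$\leq q^{n-1/2}$. Their number is bounded independently of $\fp$, and $R_\fp(0)=1$. It follows
that $R(s)=\prod_\fp R_\fp(q^{-s})$ converges absolutely to a holomorphic function without
zeros for $\operatorname{Re}s>n+\frac12=d-\frac12$. Multiplying (5.1.1) over $\fp$ gives the
formula, the finitely many omitted factors of $L(M,s-n)$ being absorbed in $R(s)$.

Finally, $L(M,s)$ is meromorphic on $\CC$, with a pole at $s=1$ of order
$\dim M^{G_k}=\rk A(K)$.
\end{proof}

Keep the model used in this proof. Let $U_\fp$ be the fibre of $\cU$ over $\fp$, with ground
field $\FF_\fp$ of order $q_\fp$. For $u\in U_\fp(\FF_\fp)$ let $a_u$ be the trace of $\Fr_u$
on $H^1(\cA_{\ol u},\QQ_\ell)$.

\begin{corollary}\label{cor:nagao}
Let the assumptions be as in Theorem \ref{thm:L}.

{\rm(i)} Nagao's formula holds for $A$:
$$
\lim_{X\to\infty}\frac1X\sum_{q_\fp\leq X}\frac{-\log q_\fp}{q_\fp^{\,n}}
\sum_{u\in U_\fp(\FF_\fp)}a_u=\rk A(K).
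$$

{\rm(ii)} For all but finitely many $\fp$, the analogue of Conjecture \ref{conj} holds for the
reduction of $A$ over the function field of $U_\fp$, that is,
$\ord_{s=n}L_\fp(s)=\rk\cA(U_\fp)$.
\end{corollary}

\begin{proof}
By the computation above, the inner sum in (i) is
$-q_\fp^{\,n}\operatorname{tr}(\Fr_\fp\mid M)+O(q_\fp^{\,n-1/2})$. Now apply Chebotarev's
density theorem.

For almost all $\fp$, the sections in (5.0) have reductions on $U_\fp\times\ol\FF_\fp$, and
specialization is an isomorphism on $H^0$ and $H^1$ of $V_\ell\cA$, compatible with Kummer
classes. The vanishing of $H^0$ shows that $\cA(U_\fp\times\ol\FF_\fp)$ is finitely generated
\cite{LN}. So its tensor product with $\QQ_\ell$ injects into $H^1=M\otimes\QQ_\ell$, and the
reduced sections show that it surjects. Hence $\rk\cA(U_\fp)=\dim M^{\Fr_\fp}$. By (5.1.1)
this is the order of $L_\fp(s)$ at $s=n$.
\end{proof}

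\section{Finiteness of the Tate--Shafarevich group}

In this section $A$ may have a flat part. Theorem \ref{thm:B} is contained in the following.

\begin{theorem}\label{thm:sha}
Assume that $A$ has many moduli, and let $\cU$ be any model.

{\rm(i)} There is an integer $c\geq1$ which, for every $m\geq1$, kills the cokernel of
$$
\delta_m:A(K)\to H^1(\pi_1(U),A[m]).
$$

{\rm(ii)} The map $A(K)\otimes\QQ_\ell\to H^1(\pi_1(U),V_\ell A)$ is bijective for every
$\ell$.

{\rm(iii)} The group $\Sha(A,\cU)$ is finite.
\end{theorem}

Call a family of homomorphisms indexed by $m\geq1$ \emph{almost bijective} if a single
positive integer kills all the kernels and cokernels. This property satisfies the two out of
three rule for compositions. If the maps are equivariant for a group, it passes to the
invariants. We need a known consequence of the theorems of Faltings and Zarhin.

\begin{lemma}\label{lem:FZ}
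Let $A_1,A_2$ be abelian varieties over a finitely generated field $F$ of characteristic zero.
Then the maps $\Hom_F(A_1,A_2)/m\to\Hom_{G_F}(A_1[m],A_2[m])$ are almost bijective.
\end{lemma}

\begin{proof}
Put $P_\ell=\Hom(T_\ell A_1,T_\ell A_2)$. Faltings' theorem \cite{Fa} says that
$P_\ell^{G_F}=\Hom_F(A_1,A_2)\otimes\ZZ_\ell$. So for $m=\ell^i$ the map is injective, with
cokernel $H^1(G_F,P_\ell)[\ell^i]$. The torsion subgroup of $H^1(G_F,P_\ell)$ is finite, being
the quotient of $(P_\ell\otimes\QQ_\ell/\ZZ_\ell)^{G_F}$ by its divisible part. For all but
finitely many $\ell$ the map is bijective for $m=\ell$ (\cite{Z1}; for finitely generated
fields see \cite{SZ}, \S3), and then this torsion subgroup is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sha}]
Part (i). The assertion is compatible with products and isogenies. It descends from a finite
\'etale cover of $U$, by corestriction. It also descends from a dense open subset, since
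restriction is injective on $H^1$. So we may assume that $\cA\to B$ is as in Theorem
\ref{thm:univ}. Let $\cA'$ and $x$ be given by that theorem, and let $\TT'$ be the integral
homology of $\cA'$. Consider the commutative diagram
$$
\begin{matrix}
\Hom(\TT',\TT)/m&\longrightarrow&H^1(B,\TT)/m\\[2pt]
\downarrow&&\downarrow\\[2pt]
\Hom_B(\cA'[m],\cA[m])&\xrightarrow{\ u_m\ }&H^1(B,\cA[m]),
\end{matrix}
$$
where $u_m(\psi)=\psi_*\delta_m(x)$. The upper maps are almost bijective by Theorem
\ref{thm:univ}\,(i). The vertical maps are almost bijective because the cohomology groups of
$B$ with coefficients in a lattice are finitely generated. Hence the $u_m$ are almost
bijective.

Choose a finitely generated extension $k'\subset\CC$ of $k$ such that $\cA'$ and $x$ are
defined over $U_{k'}$, and put $K'=k'(U)$. The groups in the lower row do not change when $B$
is replaced by $U_{\ol{k'}}$, and $u_m$ is $G_{k'}$-equivariant. On
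$H^1(B,\cA[m])=H^1(U_{\ol k},\cA[m])$ the group $G_{k'}$ acts through $G_k$. Take invariants,
and apply Lemma \ref{lem:FZ} over $K'$. We obtain an integer $c_1\geq1$, independent of $m$,
such that for each $h\in H^1(U_{\ol k},\cA[m])^{G_k}$ there is a homomorphism $\psi$ between
the generic fibres of $\cA'$ and $\cA$ over $K'$ with
$$
c_1h=\psi_*\delta_m(x)=\delta_m(y),\qquad y=\psi(x)\in\cA(B).
$$
By (5.0), $y$ is defined over $k_1$. Its trace $y_0\in A(K)$ has class $c_1[k_1:k]\,h$ in
$H^1(U_{\ol k},\cA[m])$.

The kernel of $H^1(\pi_1(U),A[m])\to H^1(U_{\ol k},\cA[m])^{G_k}$ is $H^1(G_k,\cA(B)[m])$. It
is killed by the order $c_2$ of the torsion subgroup of $\cA(B)$. Thus $c=c_1c_2[k_1:k]$ has
the required property.

\medskip
Part (ii) follows from (i) on passing to the limit over $m=\ell^i$, since $A(K)$ is finitely
generated and $\delta_m$ has kernel $mA(K)$.

\medskip
Part (iii). Let $\xi\in\Sha(A,\cU)$ be killed by $m$, and lift it to
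$\tilde\xi\in H^1(K,A[m])$. At a point $v$ of codimension one of $\cU[1/m]$, the group
$A(K_v^{sh})$ is divisible by $m$, because $A$ has good reduction. So $\tilde\xi$ vanishes
over $K_v^{sh}$. By purity of the branch locus,
$$
\tilde\xi\in H^1\bigl(\pi_1(\cU[1/m]),A[m]\bigr).
$$
In particular $\tilde\xi\in H^1(\pi_1(U),A[m])$, and (i) gives $c\,\xi=0$. We may therefore
take $m=c$ for all $\xi$. The group $H^1(\pi_1(\cU[1/c]),A[c])$ is finite, since $\cU[1/c]$
has only finitely many \'etale covers of each degree (the Hermite--Minkowski theorem for flat
schemes of finite type over $\ZZ$; see \cite{HH}). Hence $\Sha(A,\cU)$ is finite.
\end{proof}

\section{A class of examples}

\begin{corollary}
Let $g\geq2$, and let $K$ be any finitely generated field of characteristic zero containing
algebraically independent elements $t_1,\dots,t_{g+1}$. For $a\in K^\times$ let $A$ be the
Jacobian of the curve
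$$
ay^2=x^{2g+1}+t_{g+1}x^{g+1}+\dots+t_1x+1.
$$
Then Conjecture \ref{conj} holds for $A$, and $\Sha(A,\cU)$ is finite for every model $\cU$.
\end{corollary}

\begin{proof}
The trinomial $x^{2g+1}+tx+1$ has the full symmetric group as its Galois group over $\CC(t)$.
Indeed the cover $t=-(x^{2g+1}+1)/x$ is connected and simply branched over each finite branch
point, so its group is transitive and generated by transpositions. By specialization, the
polynomial in the statement has full Galois group over $\QQ(t_1,\dots,t_{g+1})$. Zarhin's
theorem \cite{Z2} says that, in characteristic zero, a polynomial of degree $\geq5$ with full
Galois group defines a hyperelliptic Jacobian with geometric endomorphism ring $\ZZ$.

Our polynomial is monic, has constant term $1$, and has no term in $x^{2g}$. A given curve has
only finitely many equations of this shape. So $\mu(A)=g+1$ by Torelli's theorem, and Theorems
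\ref{thm:A} and \ref{thm:B} apply.
\end{proof}

With real multiplication, two moduli suffice in every dimension.

\begin{corollary}
Let $A$ be an abelian variety of dimension $g$ over a finitely generated field $K$ of
characteristic zero. Assume that $A_{\ol K}$ is simple, that $\End(A_{\ol K})\otimes\QQ$
contains a totally real field of degree $g$, and that $\mu(A)\geq2$. Then Conjecture
\ref{conj} holds for $A$, and $\Sha(A,\cU)$ is finite for every model $\cU$.
\end{corollary}

\begin{proof}
Here $\rho=1$. Apply Proposition \ref{prop:noflat}\,(ii) and Theorems \ref{thm:L} and
\ref{thm:sha}.
\end{proof}

\begin{example}\label{ex:K3}
The inequality in Theorem \ref{thm:C} cannot be weakened. Let $Y\subset\PP^g$, $g\geq3$, be a
complex K3 surface of degree $2g-2$ whose Picard group is generated by the hyperplane class.
Let $\cA\to B$ be the family of Jacobians of its smooth hyperplane sections. The monodromy is
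Zariski dense in the symplectic group, so the geometric generic fibre has endomorphism ring
$\ZZ$. Moreover $\cA\to B$ is an open part of the Beauville--Mukai Lagrangian fibration of a
compact hyperk\"ahler manifold over the dual projective space. The period map of such a
fibration is constant or generically finite \cite{Ba}. Hence $\mu(\cA)=g$.

The symplectic form has a nonzero class in $H^2(\cA,\CC)$. It vanishes on the fibres. It also
vanishes on the zero section, because projective space has no holomorphic $2$-forms. So it
gives a nonzero class of type $(1,-1)$ in $H^1(B,\VV_\CC)$. By Lemma \ref{lem:std}\,(iii),
some continuous section of $\cA\to B$ is not homotopic to an algebraic one.
\end{example}

\begin{thebibliography}{BCFN}

\bibitem[ACZ]{ACZ} Y. Andr\'e, P. Corvaja and U. Zannier, The Betti map associated to a section
of an abelian scheme, Invent. Math. \textbf{222} (2020), 161--202.

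\bibitem[Ax]{Ax} J. Ax, On Schanuel's conjectures, Ann. of Math. \textbf{93} (1971), 252--268.

\bibitem[Ba]{Ba} B. Bakker, A short proof of a conjecture of Matsushita, arXiv:2209.00604.

\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, A differential
approach to Ax--Schanuel, I, arXiv:2102.03384.

\bibitem[De1]{De1} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IHES \textbf{40} (1971),
5--57.

\bibitem[De2]{De2} P. Deligne, \'Equations diff\'erentielles \`a points singuliers
r\'eguliers, Lecture Notes in Math. \textbf{163}, Springer, 1970.

\bibitem[De3]{De3} P. Deligne, La conjecture de Weil II, Publ. Math. IHES \textbf{52} (1980),
137--252.

\bibitem[De4]{De4} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, in: Discrete
Groups in Geometry and Analysis, Progr. Math. \textbf{67}, Birkh\"auser, 1987, 1--19.

\bibitem[EKQ]{EKQ} V. Ertl, T. Keller and Y. Qin, Comparison of different Tate conjectures,
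arXiv:2012.01337.

\bibitem[Fa]{Fa} G. Faltings, Complements to Mordell, in: G. Faltings, G. W\"ustholz et al.,
Rational Points, Vieweg, 1984, Chapter VI.

\bibitem[FJ]{FJ} G. Frey and M. Jarden, Approximation theory and the rank of abelian varieties
over large algebraic fields, Proc. London Math. Soc. \textbf{28} (1974), 112--128.

\bibitem[Ga]{Ga} Z. Gao, Generic rank of Betti map and unlikely intersections, Compositio
Math. \textbf{156} (2020), 2469--2509.

\bibitem[HH]{HH} S. Harada and T. Hiranouchi, Smallness of fundamental groups for arithmetic
schemes, J. Number Theory \textbf{129} (2009), 2702--2712.

\bibitem[HPW]{HPW} M. Hindry, A. Pacheco and R. Wazir, Fibrations et conjecture de Tate,
J. Number Theory \textbf{112} (2005), 345--368.

\bibitem[KO]{KO} N. Katz and T. Oda, On the differentiation of De Rham cohomology classes with
respect to parameters, J. Math. Kyoto Univ. \textbf{8} (1968), 199--213.

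\bibitem[Ke]{Ke} T. Keller, On the Tate--Shafarevich group of Abelian schemes over higher
dimensional bases over finite fields, arXiv:1410.5293.

\bibitem[Kol]{Ko} J. Koll\'ar, Shafarevich maps and plurigenera of algebraic varieties,
Invent. Math. \textbf{113} (1993), 177--215.

\bibitem[LN]{LN} S. Lang and A. N\'eron, Rational points of abelian varieties over function
fields, Amer. J. Math. \textbf{81} (1959), 95--118.

\bibitem[Mi]{Mi} J. S. Milne, The Tate--\v Safarevi\v c group of a constant abelian variety,
Invent. Math. \textbf{6} (1968), 91--105.

\bibitem[MT]{MT} N. Mok and W.-K. To, Eigensections on Kuga families of abelian varieties, and
finiteness of their Mordell--Weil groups, J. Reine Angew. Math. \textbf{444} (1993), 29--78.

\bibitem[Na]{Na} K. Nagao, $\QQ(T)$-rank of elliptic curves and certain limit coming from the
local points, Manuscripta Math. \textbf{92} (1997), 13--32.

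\bibitem[No]{No} M. V. Nori, Algebraic cycles and Hodge theoretic connectivity, Invent. Math.
\textbf{111} (1993), 349--373.

\bibitem[RS]{RS} M. Rosen and J. H. Silverman, On the rank of an elliptic surface, Invent.
Math. \textbf{133} (1998), 43--67.

\bibitem[ST]{ST} M. Sa\"idi and A. Tamagawa, On the arithmetic of abelian varieties,
arXiv:1512.00773.

\bibitem[Sa]{Sa} M. Saito, Mixed Hodge modules, Publ. RIMS Kyoto Univ. \textbf{26} (1990),
221--333.

\bibitem[Si]{Si} A. Silverberg, Mordell--Weil groups of generic abelian varieties, Invent.
Math. \textbf{81} (1985), 71--106.

\bibitem[SZ]{SZ} A. N. Skorobogatov and Yu. G. Zarhin, A finiteness theorem for the Brauer
group of abelian varieties and K3 surfaces, J. Algebraic Geom. \textbf{17} (2008), 481--502.

\bibitem[Ta]{Ta} J. Tate, Algebraic cycles and poles of zeta functions, in: Arithmetical
Algebraic Geometry, Harper and Row, 1965, 93--110.

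\bibitem[Z1]{Z1} Yu. G. Zarhin, A finiteness theorem for unpolarized Abelian varieties over
number fields with prescribed places of bad reduction, Invent. Math. \textbf{79} (1985),
309--321.

\bibitem[Z2]{Z2} Yu. G. Zarhin, Hyperelliptic Jacobians without complex multiplication, Math.
Res. Lett. \textbf{7} (2000), 123--132.

\bibitem[Zu]{Zu} S. Zucker, Generalized intermediate Jacobians and the theorem on normal
functions, Invent. Math. \textbf{33} (1976), 185--222.

\end{thebibliography}

\end{document}
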